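\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{esint}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\I{\mathcal{I}}
\def\N{\mathcal{N}}
\def\M{\mathcal{M}}
\def\eps{\varepsilon}

\begin{document}

\title[The critical dimension for nonlocal operators]{The critical dimension of the extremal solution for nonlocal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet problem for $Lu=\lambda f(u)$, where $f$ is convex and $L$ is a symmetric integro-differential operator of order $2s\in(0,2)$ whose kernel is comparable, near the origin, to that of the fractional Laplacian.
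For merely measurable kernels we prove that stable solutions satisfy a universal interior H\"older estimate in dimensions $n\leq4$, for every $s$.
When $L$ is a complete Bernstein function of $-\Delta$ and $f\geq0$, we prove the estimate for $n<2(2+s+\sqrt{2s+2})$, and we deduce that the extremal solution is bounded in convex domains.

We also show that this last threshold is optimal: above it, some operator in the class has an unbounded extremal solution in the ball.
For general kernels we find unbounded extremal solutions already in dimension $6$.
Since for the fractional Laplacian there are none up to dimension $7$, the critical dimension is not determined by the order of the operator.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and results}

Given a bounded smooth domain $\Omega\subset\R^n$, we are concerned with the problem
\begin{equation}\label{pb}
\left\{ \begin{array}{rcll} Lu &=&\lambda f(u)&\textrm{in }\Omega \\
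u&=&0&\textrm{in }\R^n\setminus\Omega,\end{array}\right.
\end{equation}
with $\lambda>0$ and a nonlinearity $f\in C^1([0,\infty))$ such that
\begin{equation}\label{f}
f\ \textrm{is convex and nondecreasing},\quad f(0)>0,\quad \lim_{t\to\infty}f(t)/t=\infty.
\end{equation}
The operator is
\[Lu(x)={\rm PV}\int_{\R^n}\bigl(u(x)-u(x+y)\bigr)K(y)\,dy.\]
Its kernel $K$ is nonnegative, even and measurable, and for some $s\in(0,1)$ and $\Lambda\geq1$ it satisfies
\begin{equation}\label{K}
\frac{\Lambda^{-1}}{|y|^{n+2s}}\leq K(y)\leq \frac{\Lambda}{|y|^{n+2s}}\ \ \textrm{in }B_1,\qquad
\sup_{\R^n\setminus B_1}K+\int_{\R^n\setminus B_1}K\leq\Lambda.
\end{equation}
There is a number $\lambda^*\in(0,\infty)$ such that \eqref{pb} has a minimal bounded solution $u_\lambda$ for $\lambda<\lambda^*$ and no bounded solution for $\lambda>\lambda^*$; see Proposition \ref{existence}.
The increasing limit $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$ is the \emph{extremal solution}, and the problem is to find the dimensions in which it is bounded.

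For the Laplacian the answer is $n\leq9$.
The exponential nonlinearity was understood in the seventies \cite{JL,CR}, and the question for general $f$ was asked by Brezis and V\'azquez \cite{BV}.
After the contributions of Nedev \cite{N}, Cabr\'e and Capella \cite{CC}, and Cabr\'e \cite{C}, among others, it was settled by Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS}.

The study of \eqref{pb} for $L=(-\Delta)^s$ was started by Ros-Oton and Serra \cite{RS}.
They proved that $u^*$ is bounded if $n<4s$, and also if $n<10s$ when $f$ behaves like a power or an exponential.
Both conditions are empty for small $s$.
On the other hand, they found that the singular solution $\log|x|^{-2s}$ is unstable exactly when
\begin{equation}\label{gammas}
\frac{\Gamma(\frac n2)\Gamma(1+s)}{\Gamma(\frac{n-2s}{2})}>\frac{\Gamma^2(\frac{n+2s}{4})}{\Gamma^2(\frac{n-2s}{4})},
\end{equation}
which holds for all $s$ if $2\leq n\leq7$, and they proposed \eqref{gammas} as the condition for boundedness.
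Partial results were obtained in \cite{R,SP,CSP}.
Very recently Xiao \cite{X} has proved an interior H\"older estimate in the whole range \eqref{gammas}, for all nonnegative convex $f$, and with it the boundedness of $u^*$ in convex domains.

The results which go beyond \cite{RS} rely on the homogeneity and the rotation invariance of $(-\Delta)^s$.
In the second order case this is no restriction, because every symmetric translation invariant operator is the Laplacian in suitable coordinates.
In the nonlocal case there is an infinite dimensional family of such operators for each order, and two questions arise.
Is there a regularity theory of stable solutions for all of them, which does not degenerate as $s\downarrow0$?
And is the critical dimension a function of the order alone?
To our knowledge neither question has been answered before.
We show that the answers are yes and no, respectively, and we find the critical dimension for the class of operators that have an extension problem.

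This class consists of the \emph{complete Bernstein operators}
\begin{equation}\label{CB}
L=\psi(-\Delta),\qquad \psi(t)=\int_{(0,\infty)}\frac{t}{t+m}\,d\nu(m),
\end{equation}
where $\nu\geq0$ is a measure with $\int(1+m)^{-1}d\nu<\infty$.
They are the Dirichlet-to-Neumann maps of Caffarelli--Silvestre type extensions with a general weight; see \cite{KM}.
Their kernels are radial and decreasing.
Examples satisfying \eqref{K} are finite sums of fractional Laplacians, the relativistic operator $(1-\Delta)^s-1$, and the water wave operator $\sqrt{-\Delta}\tanh\sqrt{-\Delta}$.
Let us set
\[n_s=2\left(2+s+\sqrt{2s+2}\right).\]
Note that $6<n_s<10$, and that
\begin{equation}\label{ns}
n<n_s\quad\Longleftrightarrow\quad n-2s<2+2\sqrt{n-1}.
\end{equation}

Our main results are the next two theorems.

\begin{thm}\label{main}
Let $\Omega\subset\R^n$ be a bounded smooth domain, let $K$ satisfy \eqref{K} and $f$ satisfy \eqref{f}, and let $u^*$ be the extremal solution of \eqref{pb}.
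\begin{itemize}
\item[(i)] If $n\leq4$, then $u^*$ is locally H\"older continuous in $\Omega$.
If, in addition, $K$ is radial and nonincreasing and $\Omega$ is convex, then $u^*\in L^\infty(\Omega)$.
\item[(ii)] If $L$ is of the form \eqref{CB} and $n<n_s$, then $u^*$ is locally H\"older continuous in $\Omega$.
If, in addition, $\Omega$ is convex, then $u^*\in L^\infty(\Omega)$.
\end{itemize}
\end{thm}

\begin{thm}\label{singular}
Let $s\in(0,1)$, and assume that either
\begin{itemize}
\item[(i)] $n>n_s$, or
\item[(ii)] $n\geq6$ and $\displaystyle s<\frac{n^2-8-2n\sqrt{n-1}}{2n+4\sqrt{n-1}}$.
\end{itemize}
Then there exist a radial decreasing kernel $K$, comparable to $|y|^{-n-2s}$ in all of $\R^n$, and a function $f$ satisfying \eqref{f}, such that the extremal solution of \eqref{pb} in $\Omega=B_1$ is unbounded near the origin.
In case {\rm (i)} the operator is of the form \eqref{CB}.
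\end{thm}

Thus $n_s$ is the critical dimension for complete Bernstein operators.
The following table lists the values of $s$ for which singular stable solutions are now known to exist.
The first row is from \cite{RS,X}.
In the first two rows there are no singular solutions for larger $s$, and a dash means that there are none for any $s$.

\begin{center}
\small
\begin{tabular}{l|c|c|c|c}
 & $n=6$ & $n=7$ & $n=8$ & $n=9$\\ \hline
$(-\Delta)^s$ & -- & -- & $s\leq0.282...$ & $s\leq0.632...$\\
class \eqref{CB} & -- & $s<0.050...$ & $s<0.354...$ & $s<0.671...$\\
class \eqref{K} & $s<0.055...$ & $s<0.281...$ & $s<0.514...$ & $s<0.753...$
\end{tabular}
\end{center}

The number $n_s$ is not new.
It appears as a sufficient condition for the boundedness of radial solutions in the work of Capella, D\'avila, Dupaigne, and Sire \cite{CDDS} on the spectral fractional Laplacian, and in that of Sanz-Perela \cite{SP} on $(-\Delta)^s$.
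For $(-\Delta)^s$ it is not optimal.
Our theorems explain what this number is: it is the exact threshold when the weight of the extension is not required to be a power.

We do not know what happens for general kernels when $n=5$, nor for complete Bernstein operators at the three values of $s$ for which $n_s$ is an integer.
Our arguments use the convexity of $f$ in an essential way, and near $\partial\Omega$ they are limited to the setting of the moving planes method.

Theorem \ref{main} is a consequence of an interior estimate which does not depend on $f$.
To state it, let
\[\E(v,w)=\frac12\int_{\R^n}\int_{\R^n}\bigl(v(x)-v(y)\bigr)\bigl(w(x)-w(y)\bigr)K(x-y)\,dx\,dy.\]

\begin{defi}
Let $f\in C^1(\R)$.
By a \emph{stable solution} of $Lu=f(u)$ in a ball $B$ we mean a distributional solution $u\in L^1(\R^n)\cap L^\infty(\R^n)$ such that
\begin{equation}\label{stable}
\int_B f'(u)\xi^2\,dx\leq \E(\xi,\xi)
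\end{equation}
for every $\xi\in H^s(\R^n)$ with compact support in $B$.
\end{defi}

\begin{thm}\label{interior}
Let $K$ satisfy \eqref{K}, let $f\in C^1(\R)$ be convex, and let $u$ be a stable solution of $Lu=f(u)$ in $B_1$.
Assume that either
\begin{itemize}
\item[(i)] $n\leq4$, or
\item[(ii)] $L$ is of the form \eqref{CB}, $f\geq0$, and $n<n_s$.
\end{itemize}
Then
\[\|u\|_{C^\alpha(B_{1/2})}\leq C\|u\|_{L^1(\R^n)},\]
where $\alpha>0$ and $C$ depend only on $n$, $s$, and $\Lambda$.
\end{thm}

We prove Theorem \ref{interior} by blow-up, in the manner of \cite{Si,Se}.
For part (i) only translations are available.
Since $f$ is convex, the second differences $z$ of $u$ are subsolutions of the linearized equation, and stability then bounds the nonlocal interaction between $z^+$ and $z^-$.
The use of such an interaction term goes back to Cinti, Serra, and Valdinoci \cite{CSV}, who worked with first derivatives; see also \cite{X}.
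The resulting inequality involves neither $f$ nor the precise form of $K$, and it is strong enough to give the following Liouville theorem.

\begin{prop}\label{liouville}
Let $n\leq4$, $0<\alpha<\min\{s,\frac12\}$, $A>0$, and $[U]_{C^\alpha(\R^n)}<\infty$.
Assume that for each $h\in\R^n$ the function $z_h=2U-U(\cdot+h)-U(\cdot-h)$ satisfies
\begin{equation}\label{cacc}
\iint\frac{z_h^+(x)z_h^-(y)\eta(x)^2}{|x-y|^{n+2s}}\,dx\,dy\leq A\iint\frac{z_h^+(x)z_h^+(y)\bigl(\eta(x)-\eta(y)\bigr)^2}{|x-y|^{n+2s}}\,dx\,dy
\end{equation}
for all $\eta\in C_c^\infty(\R^n)$.
Then $U$ is constant.
\end{prop}

For part (ii) we use the corrected radial derivative introduced by Xiao \cite{X}.
His analysis of it depends on the explicit symbol of $(-\Delta)^s$ in polar coordinates, which has no counterpart here.
Instead, we write $L$ as a superposition of resolvents and prove one inequality for each resolvent, with a weight depending only on $|x|$, as in the radial arguments of \cite{CC,CDDS}.

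The operators in Theorem \ref{singular} are lacunary sums.
As one zooms in, they behave alternately like the Laplacian and like the identity minus a smoothing operator, and their order is $2s$ only on average.
A stable solution can grow at the scales of the second kind more than it decays at those of the first kind.
As in \cite{V}, we prescribe the potential $f'(u)$ as a function of $|x|$ and recover $f$ afterwards.

The plan is the following.
Section \ref{sec-exist} contains the basic facts on the extremal solution.
Proposition \ref{liouville} is proved in Section \ref{sec-liouville}, and the estimate for complete Bernstein operators in Section \ref{sec-CB}.
In Section \ref{sec-reg} we deduce Theorems \ref{interior} and \ref{main}.
Section \ref{sec-sing} is devoted to Theorem \ref{singular}.

\section{Existence of the extremal solution}
\label{sec-exist}

We will use the following standard facts; see for instance \cite{K,FR}.
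Let $H^s_0(\Omega)$ be the space of functions in $H^s(\R^n)$ that vanish outside $\Omega$.
For $g\in L^\infty(\Omega)$ there is a unique weak solution $Gg\in H_0^s(\Omega)$ of $Lv=g$ in $\Omega$, and $G$ preserves order.
We extend $G$ to all nonnegative measurable functions by monotone convergence.
Weak solutions in $H^s_0(\Omega)$ of $Lv=c(x)v+g$, with $c$ and $g$ bounded, are bounded.
Finally, if $v\in L^\infty(\R^n)$ and $Lv$ is bounded in a ball $B$, then $v\in H^s_{\rm loc}(B)\cap C^{\alpha_0}_{\rm loc}(B)$ for some $\alpha_0=\alpha_0(n,s,\Lambda)>0$.

We also record the identity
\begin{equation}\label{identity}
\E(v\eta,v\eta)=\E(v,v\eta^2)+\frac12\iint v(x)v(y)\bigl(\eta(x)-\eta(y)\bigr)^2K(x-y)\,dx\,dy.
\end{equation}

The next result is the analogue of \cite[Proposition 1.2]{RS}.

\begin{prop}\label{existence}
Assume \eqref{f} and \eqref{K}, and let $\lambda^*$ be the supremum of those $\lambda$ for which \eqref{pb} has a nonnegative bounded solution.
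Then $0<\lambda^*<\infty$.
For $\lambda<\lambda^*$ there is a minimal solution $u_\lambda$, which is bounded, increases with $\lambda$, and satisfies $\int_\Omega\lambda f'(u_\lambda)\xi^2\leq\E(\xi,\xi)$ for all $\xi\in H_0^s(\Omega)$.
Moreover, $\|u_\lambda\|_{L^1(\Omega)}\leq C$ with $C$ independent of $\lambda$.
\end{prop}

\begin{proof}
Whenever there is a nonnegative bounded supersolution, the iteration
\begin{equation}\label{iteration}
v_0=0,\qquad v_{k+1}=G\bigl[\lambda f(v_k)\bigr]
\end{equation}
increases to the minimal solution.
The function $G1$ is a supersolution for small $\lambda$, and a solution for some parameter is a supersolution for all smaller ones.
Since $f(t)\geq c(1+t)$, testing with the first eigenfunction of $L$ gives $\lambda^*<\infty$.

If $\lambda<\mu<\lambda^*$, then by convexity $w=u_\mu-u_\lambda\geq0$ satisfies $Lw\geq\lambda f'(u_\lambda)w+(\mu-\lambda)f(0)$.
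Testing with a nonnegative first eigenfunction of $L-\lambda f'(u_\lambda)$, we see that its eigenvalue is positive.
This is the stability inequality.

Taking $\xi=u_\lambda$ in it we get $\int_\Omega\bigl(u_\lambda f'(u_\lambda)-f(u_\lambda)\bigr)u_\lambda\leq0$.
By convexity, $tf'(t)-f(t)\geq\max\{-f(0),\,f'(t)-f(1)\}$, and this is at least $1$ for $t\geq t_1$, for some $t_1$.
Hence $\int_{\{u_\lambda>t_1\}}u_\lambda\leq f(0)t_1|\Omega|$.
\end{proof}

The moving planes method will enter only through the following lemma.

\begin{lem}\label{reflection}
Assume that $K$ is radial and nonincreasing.
Let $\Sigma$ be an open half-space, let $x^*$ be the reflection of $x$ across $\partial\Sigma$, and suppose that $(\Omega\cap\Sigma)^*\subset\Omega$.
If $0\leq g\in L^\infty(\Omega)$ and $g(x)\leq g(x^*)$ in $\Omega\cap\Sigma$, then $Gg(x)\leq Gg(x^*)$ in $\Sigma$.

In particular, if $\Omega=B_1$ and $g\geq0$ is bounded, radial and nonincreasing, then so is $Gg$.
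\end{lem}

\begin{proof}
Let $w(x)=Gg(x)-Gg(x^*)$ and $\xi=w^+\chi_\Sigma$.
Since $w$ is odd and $K(x-y^*)\leq K(x-y)$ for $x,y\in\Sigma$, we have $\xi\in H^s(\R^n)$ and $\E(\xi,\xi)\leq\E(w,\xi)$; see \cite{JW} or the proof of \cite[Lemma 5.1]{RS}.
As $\xi$ vanishes outside $\Omega\cap\Sigma$, both $\xi$ and its reflection are admissible test functions, and
\[\E(w,\xi)=\int\bigl(g(x)-g(x^*)\bigr)\xi\,dx\leq0.\]
Thus $\xi=0$.
For the last statement, use all the half-spaces which do not contain the origin.
\end{proof}

\section{A Liouville theorem in dimensions $n\leq4$}
\label{sec-liouville}

The goal of this section is Proposition \ref{liouville}.
Let us first see where its hypothesis comes from.

\begin{lem}\label{lem-cacc}
Let $f$ be convex, let $u$ be a stable solution in $B_R$, and let $z=2u-u(\cdot+h)-u(\cdot-h)$.
Then, for all $\eta\in C_c^\infty(B_{R-|h|})$,
\begin{multline*}
\iint z^+(x)z^-(y)\eta(x)^2K(x-y)\,dx\,dy\\
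\leq\frac12\iint z^+(x)z^+(y)\bigl(\eta(x)-\eta(y)\bigr)^2K(x-y)\,dx\,dy.
\end{multline*}
\end{lem}

\begin{proof}
By convexity, $Lz\leq f'(u)z$ in $B_{R-|h|}$.
Testing with $z^+\eta^2$ and using \eqref{stable},
\[\E(z^+,z^+\eta^2)-\E(z^-,z^+\eta^2)\leq\int f'(u)(z^+\eta)^2\leq\E(z^+\eta,z^+\eta).\]
Since $z^+z^-=0$, the term $-\E(z^-,z^+\eta^2)$ is the left hand side of the desired inequality.
We conclude by \eqref{identity}.
\end{proof}

In the rest of the section $U$ satisfies \eqref{cacc} and $[U]_{C^\alpha(\R^n)}\leq1$.
These properties are preserved by translations and by the rescalings $R^{-\alpha}U(R\,\cdot)$.
Define
\[\I(h,R)=\int_{B_R}\int_{\R^n}\frac{z_h^+(x)z_h^-(y)}{|x-y|^{n+2s}}\,dy\,dx.\]
Choosing in \eqref{cacc} a cutoff function between $B_R$ and $B_{2R}$ we find
\begin{equation}\label{I}
\I(h,R)\leq\frac{C}{R^2}\int_{B_{3R}}\int_{B_{3R}}\frac{z_h^+(x)z_h^+(y)}{|x-y|^{n+2s-2}}\,dx\,dy
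+C\int_{B_{2R}}z_h^+\int_{\R^n\setminus B_{3R}}\frac{z_h^+(y)}{|y|^{n+2s}}\,dy.
\end{equation}

The first step, valid in all dimensions, is that $U$ has almost $3/2$ derivatives in $L^2$.
This is the regularity of a concave function.

\begin{lem}\label{besov}
For every $\gamma\in(\alpha,3/2)$ there is a constant $C$ such that
\[\fint_{B_R}z_h^2\,dx\leq CR^{2\alpha-2\gamma}|h|^{2\gamma}\qquad\textrm{whenever }|h|\leq R.\]
\end{lem}

\begin{proof}
By scaling we may take $R=1$.
Let
\[\|v\|_*=\sup_{x\in\R^n}\|v\|_{L^2(B_1(x))},\qquad E(t)=\sup_{|h|\leq t}\|z_h\|_*.\]
We know that $E(t)\leq Ct^\alpha$, and \eqref{I} gives $\I(h,4)\leq CE(|h|)^2$.

Let $\theta\in(0,1)$, let $M\geq2$ be an integer, and let $0<|h|\leq t\leq1/M$.
Let $\phi$ be the characteristic function of $B_{\theta|h|}$ divided by its integral, and set $Z=\phi*z_h$.
Since $U-\phi*U=\frac12\int\phi(y)z_y\,dy$, and $z_h-Z$ is a second difference of this function,
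\begin{equation}\label{b1}
\|z_h-Z\|_*\leq2E(\theta t).
\end{equation}
For $|j|<M$ let $c_j=M-|j|$ and $Z_j=Z(\cdot+jh)$.
The identity $z_{Mh}=\sum_jc_jz_h(\cdot+jh)$ yields
\[(\phi*z_{Mh})^2\geq\sum_jc_j^2Z_j^2-2\sum_{j\neq k}c_jc_kZ_j^+Z_k^-.\]
We integrate this inequality over $B_2$.
We have $\sum_jc_j^2\geq M^3/3$ and $\int_{B_2}Z_j^2\geq\int_{B_1}Z^2$.
Moreover $Z^\pm\leq\phi*z_h^\pm$, and hence
\[\int_{B_2}Z_j^+Z_k^-\leq\frac{C}{(\theta|h|)^n}\int_{B_4}\int_{B_{2M|h|}(x)}z_h^+(x)z_h^-(y)\,dy\,dx\leq C_{M,\theta}\,|h|^{2s}\,\I(h,4).\]
Therefore $\int_{B_1}Z^2\leq C_nM^{-3}E(Mt)^2+C_{M,\theta}\,t^{2s}E(t)^2$.
The same holds in every unit ball, and with \eqref{b1} we obtain
\begin{equation}\label{b2}
E(t)\leq2E(\theta t)+C_nM^{-3/2}E(Mt)+C_{M,\theta}\,t^sE(t)\qquad\textrm{for }t\leq1/M.
\end{equation}

Choose $\theta$, $M$, and then $t_0\leq1/M$, so that $2\theta^\alpha$, $C_nM^{\gamma-3/2}$, and $C_{M,\theta}t_0^s$ are at most $1/4$.
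For $\tau>0$ let $g(t)=t^\gamma+\tau t^\alpha$ and $S=\sup_{0<t\leq1}E(t)/g(t)$, which is finite.
Since $g(\theta t)\leq\theta^\alpha g(t)$ and $g(Mt)\leq M^\gamma g(t)$, \eqref{b2} gives $S\leq\max\{\frac34S,\,Ct_0^{-\gamma}\}$.
Thus $S\leq Ct_0^{-\gamma}$, and we let $\tau\downarrow0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liouville}]
It suffices to show that $z_h$ does not change sign, for each $h\neq0$.
Indeed, the sequence $U(x+jh)$, $j\in\mathbb Z$, is then convex or concave and has sublinear growth, so it is constant.

By scaling we assume $[U]_{C^\alpha}\leq1$ and $|h|=1$, and we write $z=z_h$.
Fix
\[1+\alpha<\gamma<\min\{1+s,3/2\},\qquad \kappa=2\gamma+2-2s-2\alpha\in(0,4-2\alpha),\]
and define, for $R\geq1$,
\[X(R)=\sup_{R'\geq R}(R')^{2s-n}\I(h,R').\]
This is finite, by \eqref{I} and because $|z|\leq2$.

\emph{Step 1.}
Let $\phi_\sigma$ be a standard even mollifier supported in $B_\sigma$, and let $a_\sigma=\phi_\sigma*z^+$ and $b_\sigma=\phi_\sigma*z^-$.
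We claim that
\begin{equation}\label{l1}
\fint_{B_{4R}}a_\sigma^2\leq C\left(\frac\sigma R\right)^{2s}X(R)+CR^{2\alpha-2\gamma}(1+\sigma)^{2\gamma-4}\qquad\textrm{for }\sigma\leq R.
\end{equation}
To see this, write $a_\sigma^2\leq2a_\sigma b_\sigma+(\phi_\sigma*z)^2$.
As in the previous proof, $\int_{B_{4R}}a_\sigma b_\sigma\leq C\sigma^{2s}\I(h,5R)$.
If $\sigma\leq1$, the bound for $\phi_\sigma*z$ follows directly from Lemma \ref{besov}.
If $\sigma\geq1$, we use that $\phi_\sigma*z$ is a second difference of $\phi_\sigma*U$, so that
\[\|\phi_\sigma*z\|_{L^2(B_{4R})}\leq\|D^2\phi_\sigma*U\|_{L^2(B_{5R})}.\]
Since $D^2\phi_\sigma$ is even and has zero integral, $D^2\phi_\sigma*U=-\frac12\int D^2\phi_\sigma(y)z_y\,dy$.
By Lemma \ref{besov}, the mean square of this function in $B_{5R}$ is at most $C\sigma^{2\gamma-4}R^{2\alpha-2\gamma}$.
This proves \eqref{l1}.

\emph{Step 2.}
Let $\theta\in(0,1/8)$.
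We estimate the right hand side of \eqref{I}, and we write $C_\theta$ for the constants that depend on $\theta$.
For $\rho\leq8R$ we have $\chi_{B_\rho}\leq\phi_{\theta\rho}*\chi_{B_{2\rho}}*\phi_{\theta\rho}$, and thus, by Young's inequality,
\[\rho^{-n}\int_{B_{3R}}\int_{B_{3R}\cap B_\rho(x)}z^+(x)z^+(y)\,dy\,dx\leq C\int_{B_{4R}}a_{\theta\rho}^2.\]
We sum over $\rho=2^{3-i}R$, $i\geq0$, and use \eqref{l1}.
We find that the first term in \eqref{I}, multiplied by $R^{2s-n}$, is at most
\[C\sum_\rho\left(\frac\rho R\right)^{2-2s}\Bigl\{\theta^{2s}X(R)+R^{2\alpha-2\gamma}(1+\theta\rho)^{2\gamma-4}\Bigr\}\leq C\theta^{2s}X(R)+C_\theta R^{-\kappa}.\]
Here we used $s<1$ and $\gamma<1+s$.
The second term in \eqref{I}, multiplied by $R^{2s-n}$, is at most
\[C\sup_{R'\geq R}\left(\fint_{B_{R'}}z^+\right)^2\leq C\sup_{R'\geq R}\fint_{B_{4R'}}a_{\theta R'}^2\leq C\theta^{2s}X(R)+C_\theta R^{2\alpha-4}.\]
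These bounds are nonincreasing in $R$, so that $X(R)\leq C\theta^{2s}X(R)+C_\theta R^{-\kappa}$.
Taking $\theta$ small we get $X(R)\leq CR^{-\kappa}$, that is,
\[\I(h,R)\leq CR^{\,n-2-2\gamma+2\alpha}.\]
The exponent is negative because $n\leq4$ and $\gamma>1+\alpha$.
Since $\I(h,R)$ is nondecreasing in $R$, it vanishes.
Hence $z^+\equiv0$ or $z^-\equiv0$.
\end{proof}

\section{A weighted estimate for complete Bernstein operators}
\label{sec-CB}

Throughout this section $n\geq3$, and $L$ satisfies \eqref{K} and \eqref{CB}.
Let $R_m=m(m-\Delta)^{-1}$ and let $k_m$ be its kernel, so that
\[L=\int(I-R_m)\,d\nu(m),\qquad K=\int k_m\,d\nu(m).\]
Recall that $k_m$ is a radial probability density with exponential decay, and that
\begin{equation}\label{km}
|D^jk_m(y)|\leq C_{j,\delta}\,m\,e^{-\delta\sqrt m/2}\qquad\textrm{for }|y|\geq\delta.
\end{equation}

We first check that $\nu$ charges every scale.

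\begin{lem}\label{nu}
There are $b>1$ and $c>0$, depending only on $n$, $s$, and $\Lambda$, such that $\nu([t,bt])\geq ct^s$ for all $t\geq1$.
\end{lem}

\begin{proof}
Since $\psi(|\xi|^2)=\int(1-\cos y\cdot\xi)K(y)dy$, \eqref{K} gives $ct^s\leq\psi(t)\leq Ct^s$ for $t\geq1$.
Hence $\nu((0,t])\leq2\psi(t)\leq Ct^s$ and $\int_{(t,\infty)}d\nu/m\leq2\psi(t)/t\leq Ct^{s-1}$.
For $A>1$ it follows that
\[c(At)^s\leq\psi(At)\leq Ct^s+\nu([t,A^2t])+CA^{2s-1}t^s.\]
As $2s-1<s$, it is enough to take $A$ large.
\end{proof}

The main result of the section is a one-sided bound for spherical means.

\begin{prop}\label{weighted}
Let $f\geq0$ be convex, let $u$ be a stable solution in $B_1$, and let $\overline v_m(r)$ be the mean of $v_m=R_mu$ on $\partial B_r$.
If $0<a<2+2\sqrt{n-1}$, then
\[\int\frac{d\nu(m)}{m}\int_0^{1/4}\bigl((-\overline v_m')^+\bigr)^2r^{n-1-a}\,dr\leq C\left(\|u\|_{L^\infty(B_1)}+\|u\|_{L^1(\R^n)}\right)^2,\]
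where $C$ depends only on $n$, $s$, $\Lambda$, and $a$.
\end{prop}

Let $\N$ be the Dirichlet-to-Neumann map of the unit ball, which multiplies the spherical harmonics of degree $\ell$ by $\ell$.
We let it act on the angular variable of functions in $\R^n$.
Following \cite{X}, we set
\[\mathcal Dv=\N v-r\partial_rv,\qquad r=|x|.\]
Since $\N$ commutes with $\Delta$ and $r\partial_r$, and $-\Delta_{S^{n-1}}=\N(\N+n-2)$, we have
\begin{equation}\label{D1}
\Delta\mathcal Dv=\mathcal D\Delta v-2\Delta v,\qquad -r^2\Delta v=(\N+n-2+r\partial_r)\mathcal Dv,
\end{equation}
and $\int_{\partial B_r}(\mathcal Dv)^2\leq2r^2\int_{\partial B_r}|\nabla v|^2$.
The semigroup $e^{-t\N}$ is given by the Poisson kernel, which is positive, symmetric, and has mass one.
Hence, for $v\in H^1(S^{n-1})$,
\begin{equation}\label{D2}
\int_{S^{n-1}}v^+\N v\geq0,\qquad\textrm{and}\qquad\N f(v)\leq f'(v)\N v
\end{equation}
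if $v$ is bounded and $f$ is convex.
Indeed, both inequalities are clear with $(I-e^{-t\N})/t$ in place of $\N$.

\begin{proof}[Proof of Proposition \ref{weighted}]
We may assume that $\|u\|_{L^\infty(B_1)}+\|u\|_{L^1(\R^n)}=1$.

\emph{Step 1.}
We begin with some preliminary bounds.
Since $|t^j\psi^{(j)}(t)|\leq j!\,\psi(t)$, the function $\psi(|\xi|^2)$ is an elliptic symbol of order $2s$ for $|\xi|\geq1$, while its low frequency part maps $L^1$ into $C^\infty$.
Thus $Lu\in H^t_{\rm loc}(B_1)$ implies $u\in H^{t+2s}_{\rm loc}(B_1)$.
As $f\in C^1$ and $u$ is bounded, a bootstrap argument gives $u\in H^{1+2s}_{\rm loc}(B_1)$.
Let $\chi\in C_c^\infty(B_{7/8})$ be equal to $1$ in $B_{3/4}$, and let $L_M=\int_{(0,M]}(I-R_m)d\nu$.
Using the Fourier transform for $\chi u$ and \eqref{km} for $(1-\chi)u$, we see that
\begin{equation}\label{LM}
L_Mu\to Lu=f(u)\quad\textrm{in }H^1(B_{1/2})\textrm{ as }M\to\infty.
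\end{equation}

Since $f\geq0$ and $\int f(u)\chi^2=\int uL(\chi^2)\leq C$, identity \eqref{identity} gives $\E(\chi u,\chi u)\leq C$.
Now, $\frac1m|\xi|^2\frac{m^2}{(m+|\xi|^2)^2}\leq\frac{|\xi|^2}{m+|\xi|^2}$, and therefore $\int\frac{d\nu}{m}\|\nabla R_m(\chi u)\|_{L^2}^2\leq\E(\chi u,\chi u)$.
Using again \eqref{km} for $(1-\chi)u$, we arrive at
\begin{equation}\label{energy}
\int\frac{d\nu(m)}{m}\int_{B_{1/2}}|\nabla v_m|^2\,dx\leq C.
\end{equation}

\emph{Step 2.}
We next prove an inequality for each fixed $m$.
Let $z=\mathcal Du$ and $z_m=\mathcal Dv_m$ in $B_1$.
From $-\Delta v_m=m(u-v_m)$ and \eqref{D1},
\begin{equation}\label{zm}
-\Delta z_m=m(z-z_m)+2\Delta v_m.
\end{equation}
Let $\eta(r)$ be a Lipschitz function vanishing for $r\geq1/2$, and let $\xi=z^+\eta$.
By Plancherel's theorem,
\[\int\xi\,(I-R_m)\xi=\min_{\zeta\in H^1(\R^n)}\int\Bigl\{(\xi-\zeta)^2+\frac1m|\nabla\zeta|^2\Bigr\}.\]
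We take $\zeta=z_m^+\eta$.
Testing \eqref{zm} with $z_m^+\eta^2$,
\[\int|\nabla\zeta|^2=\int\bigl\{m(z-z_m)+2\Delta v_m\bigr\}z_m^+\eta^2+\int(z_m^+)^2(\eta')^2.\]
Since $(z^+-z_m^+)^2\leq(z-z_m)(z^+-z_m^+)$, we deduce that
\[\int\xi\,(I-R_m)\xi-\int(z-z_m)z^+\eta^2\leq\frac1m\int\Bigl\{2\Delta v_m\,z_m^+\eta^2+(z_m^+)^2(\eta')^2\Bigr\}.\]
On the other hand, \eqref{D1}, \eqref{D2}, and an integration by parts in $r$ give
\[\begin{split}
-\int2\Delta v_m\,z_m^+\eta^2&\geq\int\frac{\eta^2}{r^2}\bigl(2(n-2)+r\partial_r\bigr)(z_m^+)^2\\
&=\int\frac{(z_m^+)^2}{r^2}\bigl((n-2)\eta^2-2r\eta\eta'\bigr).
\end{split}\]
The integrals converge at the origin by Hardy's inequality.
Setting $q=(n-2)\eta^2-2r\eta\eta'-r^2(\eta')^2$, we have shown that
\begin{equation}\label{slice}
\int\xi\,(I-R_m)\xi-\int\mathcal D(u-R_mu)\,z^+\eta^2\leq-\frac1m\int\frac{(z_m^+)^2}{r^2}\,q.
\end{equation}

\emph{Step 3.}
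Take $\eta=\max\{r,\delta\}^{-a/2}\eta_0(r)$, where $\delta<1/4$ and $\eta_0$ is a cutoff function equal to $1$ for $r\leq1/4$.
Our assumption on $a$ says that $n-2+a-a^2/4>0$.
Hence $q\geq c\eta^2$ in $B_{1/4}$, while $|q|\leq C$ outside $B_{1/4}$.

We integrate \eqref{slice} with respect to $\nu$ over $(0,M]$ and let $M\to\infty$.
By \eqref{LM}, the left hand side converges to
\[\E(\xi,\xi)-\int\mathcal D\bigl(f(u)\bigr)z^+\eta^2\geq\E(\xi,\xi)-\int f'(u)\xi^2\geq0,\]
where we have used \eqref{D2} and stability.
Therefore, by \eqref{energy},
\[\int\frac{d\nu}{m}\int_{B_{1/4}}\frac{(z_m^+)^2}{r^2}\,\eta^2\leq C\int\frac{d\nu}{m}\int_{B_{1/2}}|\nabla v_m|^2\leq C.\]
The mean of $z_m$ on $\partial B_r$ is $-r\overline v_m'(r)$.
The result follows from Jensen's inequality, letting $\delta\downarrow0$.
\end{proof}

\section{Regularity in low dimensions}
\label{sec-reg}

We now put together the results of the last two sections.

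\begin{proof}[Proof of Theorem \ref{interior}]
Fix $0<\alpha<\min\{\alpha_0,s,\frac12\}$.
In case (ii) we may assume $n\geq5$, and by \eqref{ns} we may also require that
\[a:=n-2s+2\alpha<2+2\sqrt{n-1}.\]
The quantity
\[S(u)=\sup\left\{d^{n+\alpha}[u]_{C^\alpha(B_d(x))}\,:\,B_{4d}(x)\subset B_{3/4}\right\}\]
is finite, and it is enough to prove that $S(u)\leq C\|u\|_{L^1(\R^n)}$.
Suppose that there are operators, nonlinearities, and solutions $u_j$ as in the statement with $S(u_j)>j\|u_j\|_{L^1(\R^n)}$.

\emph{Step 1.}
We construct a blow-up limit.
Choose a ball $B_{d_j}(x_j)$ which gives at least half of $S(u_j)$, and let $w_j=d_j^nS(u_j)^{-1}u_j(x_j+d_j\,\cdot)$.
This is a stable solution in $B_4$ of an equation of the same type.
Its kernel satisfies the first condition in \eqref{K}, and the second one with $C\Lambda$ in place of $\Lambda$.
Moreover,
\[[w_j]_{C^\alpha(B_1)}\geq\tfrac12,\qquad[w_j]_{C^\alpha(B_3)}\leq C,\qquad\|w_j\|_{L^1(\R^n)}\to0.\]
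In particular $w_j\to0$ uniformly in $B_3$.
Take $y_j,y_j'\in B_1$ with $|w_j(y_j)-w_j(y_j')|\geq r_j^\alpha/4$, where $r_j=|y_j-y_j'|>0$.
Then $r_j\to0$, and a subsequence of
\[U_j(x)=r_j^{-\alpha}\bigl(w_j(y_j+r_jx)-w_j(y_j)\bigr)\]
converges locally uniformly to a \emph{nonconstant} function $U$ with $[U]_{C^\alpha(\R^n)}\leq C$.

The kernel $K_j$ of the equation for $U_j$ satisfies $\Lambda^{-1}\leq|y|^{n+2s}K_j(y)\leq\Lambda$ in $B_{1/r_j}$.
Considering separately $|y|\leq1/r_j$ and $|y|>1/r_j$, we find that
\begin{equation}\label{tail}
\int_{\R^n\setminus B_\rho}\bigl(1+|U_j(x+y)|\bigr)K_j(y)\,dy\leq C\rho^{\alpha-2s}+Cr_j^{2s-\alpha}
\end{equation}
for $\rho\geq1$, $x$ in a bounded set, and $j$ large.

\emph{Step 2.}
Assume (i).
By Lemma \ref{lem-cacc} and scaling, the second differences of $U_j$ satisfy the inequality of that lemma with kernel $K_j$.
We pass to the limit, using Fatou's lemma on the left hand side and \eqref{tail} on the right hand side, and we obtain \eqref{cacc} with $A=\Lambda^2$.
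By Proposition \ref{liouville}, $U$ is constant.
This is a contradiction.

\emph{Step 3.}
Assume (ii), and let $\nu_j$ be the measure in \eqref{CB} for the equation of $w_j$.
Restrict $\nu_j$ to $[r_j^{-2},br_j^{-2}]$, normalize it, and push it forward by $m\mapsto r_j^2m$.
This gives a probability measure $\pi_j$ on $[1,b]$, and we may assume that $\pi_j\to\pi$ weakly.
Since the kernels $k_m$ decay exponentially,
\[W_j:=\int R_mU_j\,d\pi_j(m)\longrightarrow W:=\int R_mU\,d\pi(m)\quad\textrm{locally uniformly.}\]

Fix $x_0\in\R^n$ and let $\overline W_j(t)$ be the mean of $W_j$ on $\partial B_t(x_0)$.
We apply Proposition \ref{weighted} to $w_j$ in $B_1(y_j+r_jx_0)$, and keep only the values $m\in[r_j^{-2},br_j^{-2}]$.
By Lemma \ref{nu}, Jensen's inequality, and the change of variables $r=r_jt$,
\[r_j^{2-2s}\,r_j^{\,n-a-2+2\alpha}\int_0^{1/(4r_j)}\bigl((-\overline W_j')^+\bigr)^2t^{n-1-a}\,dt\longrightarrow0.\]
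The powers of $r_j$ cancel, by the choice of $a$.
Hence the spherical means of $W$ about any point are nondecreasing in the radius.

Along a subsequence, $K_j$ converges weakly-$*$, locally in $\R^n\setminus\{0\}$, to a radial kernel $K_\infty$ comparable to $|y|^{-n-2s}$.
Let $L_\infty$ be the corresponding operator.
Since the nonlinearities are nonnegative, \eqref{tail} gives $L_\infty U\geq0$ in the sense of distributions.
Thus any mollification $\widetilde W$ of $W$ satisfies $L_\infty\widetilde W\geq0$ pointwise.
But $K_\infty$ is radial and positive, and $\widetilde W(x)$ does not exceed any spherical mean of $\widetilde W$ about $x$.
It follows that $\widetilde W$ has the mean value property.
Therefore $W$ is harmonic, and since it grows sublinearly it is constant.

Finally, the multiplier $\int\frac{m}{m+|\xi|^2}d\pi(m)$ is smooth and positive, so the Fourier transform of $U$ is supported at the origin.
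Then $U$ is a polynomial with sublinear growth, that is, a constant.
This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Extend $f$ to a nonnegative convex $C^1$ function on $\R$.
By Proposition \ref{existence} and Theorem \ref{interior}, the functions $u_\lambda$ are bounded in a H\"older norm on each compact subset of $\Omega$, uniformly in $\lambda$.
This proves the local statements.

Assume now that $\Omega$ is convex and that $K$ is radial and nonincreasing, as is always the case under \eqref{CB}.
Let $r_0>0$ be such that $\Omega$ is a union of balls of radius $r_0$, with one of them tangent at each boundary point.
Let $x\in\Omega$ be at distance less than $r_0/2$ from $\partial\Omega$, let $x_0$ be its nearest boundary point, and let $e$ be the outer normal at $x_0$.
Set $\Sigma=\{y:(y-x_0)\cdot e>-r_0/2\}$.
By convexity, every ball of radius $r_0$ contained in $\Omega$ has its center outside $\Sigma$, and hence $(\Omega\cap\Sigma)^*\subset\Omega$.
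Applying Lemma \ref{reflection} at each step of \eqref{iteration} we get $u_\lambda(x)\leq u_\lambda(x^*)$.
Since ${\rm dist}(x^*,\partial\Omega)\geq r_0/2$, the interior bound holds in all of $\Omega$.
\end{proof}

\section{Singular extremal solutions}
\label{sec-sing}

This last section contains the proof of Theorem \ref{singular}.
We treat its two cases at the same time; note that $n\geq6$ in both.
Let $H=(n-2)^2/4$, and define
\[\begin{array}{llll}
\textrm{in case (i):}& T=(1-\Delta)^{-1},& \omega(r)=(1+Hr^{-2})^{-1},& d=2;\\[1mm]
\textrm{in case (ii):}& T=e^{\Delta},& \omega(r)=(1+Hr^{-2}+c_0r^{-d})^{-1},& 4\leq d<n.
\end{array}\]
We choose $d$, $b$, $p$, and $q$ such that
\begin{equation}\label{par1}
\frac n2+\sqrt{n-1}<b<n,\qquad0<p<\frac{d+2s}{d+2},
\end{equation}
with $0<q<(1-s)/2$ in case (i) and $q=0$ in case (ii), and such that
\begin{equation}\label{par2}
p(n+2-b)+q(n-b)>2+2s.
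\end{equation}
This is where the hypotheses are used.
Indeed, when $b$ tends to its lower bound and $d$, $p$, $q$ to their upper bounds, \eqref{par2} becomes
\[\frac n2-\sqrt{n-1}>1+s\qquad\textrm{or}\qquad\frac{n+2s}{n+2}\left(2+\frac n2-\sqrt{n-1}\right)>2+2s,\]
and these are conditions (i) and (ii), respectively.

If $c_0>0$ is small enough, then
\begin{equation}\label{Tomega}
\int_{\R^n}\xi\,T\xi\leq\int_{\R^n}\omega\,\xi^2\qquad\textrm{for all }\xi\in L^2(\R^n).
\end{equation}
To check this, let $v=T\xi$.
We have $\int v^2/\omega\leq\int vT^{-1}v=\int\xi v$.
In case (i) this is Hardy's inequality.
In case (ii) we use in addition that $e^t\geq1+t+ct^{d/2}$, and that $(-\Delta)^{d/2}\geq c|x|^{-d}$ as quadratic forms for $d<n$; see \cite{H}.
Now \eqref{Tomega} follows from $(\int\xi v)^2\leq\int\omega\xi^2\int v^2/\omega$.

Let $\eps>0$ be small, to be fixed below, and let $T_j$ be the operator obtained from $T$ by replacing $\Delta$ with $\eps^{2j}\Delta$.
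Define
\[L=\sum_{j\in\mathbb Z}\eps^{-2sj}(I-T_j),\qquad V_0(r)=\sum_{j\in\mathbb Z}\eps^{-2sj}\bigl(1-\omega(r/\eps^j)\bigr).\]
If $k$ is the kernel of $T$, then $K(y)=\sum_j\eps^{-(n+2s)j}k(y/\eps^j)$.
This function is continuous away from the origin, positive, radial and decreasing, and $K(\eps y)=\eps^{-n-2s}K(y)$.
Hence it is comparable to $|y|^{-n-2s}$.
In case (i), $L$ is of the form \eqref{CB}, with $\nu=\sum_j\eps^{-2sj}\delta_{\eps^{-2j}}$.
Likewise, $V_0$ is continuous, decreasing, and comparable to $r^{-2s}$.
We set $V=V_0-V_0(1)$.
Rescaling \eqref{Tomega} and summing in $j$,
\begin{equation}\label{coercive}
\int V\xi^2+V_0(1)\int\xi^2\leq\E(\xi,\xi)\qquad\textrm{for all }\xi\in H^s(\R^n).
\end{equation}

We will construct a radial solution with $f'(u)=V$.
Its derivative solves a linear equation in dimension $n+2$, and we need a subsolution of that equation.
We denote by $\widetilde T$, $\widetilde T_j$, and $\widetilde L$ the operators given by the same formulas in $\R^{n+2}$.

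\begin{lem}\label{barrier}
If $\eps$ is small enough, there exist $\vartheta\in(0,1)$, $C>0$, and a positive continuous radial function $\Theta$ in $\R^{n+2}$ with the following property.
For all large $J$ there is a radial Lipschitz function $\Phi_J\geq0$, supported in $B_{1/2}\subset\R^{n+2}$, such that
\[\widetilde L\Phi_J-V\Phi_J\leq-\Theta+C\vartheta^J\eps^{-nJ}\chi_{\{r\leq C\eps^J\}}\]
in the sense of distributions in $\R^{n+2}$.
\end{lem}

\begin{proof}
In Steps 1 to 3 the constants do not depend on $\eps$.
Let $R=\eps^{-p}$ and $\rho=\eps^q$, and note that $\eps\leq\eps R\leq\rho\leq1$.
Let $\langle r\rangle=(r^2+\rho^2)^{1/2}$ and $b_0=n/2$.
By \eqref{par1},
\[0<b(n-b)<H<b_0(n-b_0).\]
For $\beta\in\{b,b_0\}$ let $v_\beta=\langle r\rangle^{-\beta}$ and $\phi_\beta=(1-\Delta)v_\beta$ in $\R^{n+2}$.
Then
\[\phi_\beta=(1+W_\beta)v_\beta,\qquad W_\beta=\beta\,\frac{(n-\beta)r^2+(n+2)\rho^2}{\langle r\rangle^4},\]
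and $W_\beta$ is comparable to $\langle r\rangle^{-2}$.
Our building block is the positive part of
\[\phi=\phi_b-R^{b_0-b}\phi_{b_0}.\]
For small $\eps$ we have $\phi\geq v_b/2$ in $B_{cR}$ and $\{\phi>0\}\subset B_{CR}$.

Let $\M=\widetilde L-V_0=\sum_j\eps^{-2sj}(\omega_j-\widetilde T_j)$, where $\omega_j=\omega(\cdot/\eps^j)$, and let $e=v_b/(1+r^2)$.
We claim that
\begin{equation}\label{block}
\M\phi^+\leq C\rho^{-b}\chi_{B_{C_1\rho}}-c_1e\,\chi_{\{\phi>0\}}-\eps^{2s}\widetilde T_{-1}\phi^+.
\end{equation}
The series converges in the sense of distributions, so we may estimate it term by term.
Since $\widetilde T_j$ preserves order, $(\omega_j-\widetilde T_j)\phi^+\leq\chi_{\{\phi>0\}}(\omega_j-\widetilde T_j)\phi$.

\emph{Step 1.}
We start with the term $j=0$.
We have $|(\omega-\widetilde T)\phi_\beta|\leq Cv_\beta$, and
\[(\omega-\widetilde T)\phi_\beta=\frac{\beta(n-\beta)-H+O(\rho^2/r^2)}{r^2+H}\,v_\beta\qquad\textrm{for }r\geq\rho.\]
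In case (i) this holds because $\widetilde T\phi_\beta=v_\beta$, so that the left hand side equals $(r^2W_\beta-H)v_\beta/(r^2+H)$.
In case (ii), where $\rho=1$, it follows from $\widetilde T\phi_\beta=\phi_\beta+\Delta\phi_\beta+O(r^{-\beta-4})$ and $\omega=1-Hr^{-2}+O(r^{-4})$.
Therefore, for some $C_1$ and $c_1>0$,
\[(\omega-\widetilde T)\phi\leq C\rho^{-b}\chi_{B_{C_1\rho}}-3c_1e.\]

\emph{Step 2.}
We next consider the remaining terms.
Let $j\geq1$.
We can write $I-\widetilde T=S(-\Delta)$, with $S=\widetilde T$ in case (i) and $S=\int_0^1e^{t\Delta}dt$ in case (ii).
In both cases $S$ is the convolution with an exponentially decaying probability density.
Moreover $|\Delta\phi_\beta|\leq C\langle r\rangle^{-2}\phi_\beta$, and a translation by $y$ changes this last function at most by a factor $C(1+|y|/\rho)^{n+4}$.
Since $\eps^j\leq\rho$, it follows that $|(I-\widetilde T_j)\phi_\beta|\leq C\eps^{2j}\langle r\rangle^{-2}\phi_\beta$.
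As $\omega_j\leq1$, in the set $\{\phi>0\}$ we obtain
\[\sum_{j\geq1}\eps^{-2sj}(\omega_j-\widetilde T_j)\phi\leq C\eps^{2-2s}\langle r\rangle^{-2}\phi_b\leq C\eps^{2-2s}\rho^{-4}e.\]
For $j\leq-1$ we use that $\omega(r)\leq Cr^d$.
In the set $\{\phi>0\}$ this gives
\[\sum_{j\leq-1}\eps^{-2sj}\omega_j\phi^+\leq C\eps^{d+2s}r^d(1+r^{-2})v_b\leq C\eps^{d+2s}R^{d+2}e.\]
By the choice of $p$ and $q$, both right hand sides are at most $c_1e$ when $\eps$ is small.
Discarding the terms $-\eps^{-2sj}\widetilde T_j\phi^+\leq0$ with $j\leq-2$, we get \eqref{block}.

\emph{Step 3.}
We now show that the positive term in \eqref{block} is compensated by a smaller copy of the block.
The function $\phi^+(\cdot/\eps)$ is supported in $B_{C\eps R}\subset B_{C\rho}$, and its integral is at least $c\eps^{n+2}R^{n+2-b}$.
In both cases the kernel of $\widetilde T$ is at least $c\rho^{-n}$ in $B_{(C+C_1)\rho}$.
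Hence, if $C_2$ is large and $\mu=C_2\eps^{-n-2}R^{b-n-2}\rho^{n-b}$, then
\begin{equation}\label{link}
\mu\,(\widetilde T_{-1}\phi^+)(\cdot/\eps)=\mu\,\widetilde T\bigl[\phi^+(\cdot/\eps)\bigr]\geq C\rho^{-b}\chi_{B_{C_1\rho}},
\end{equation}
with the same $C$ as in \eqref{block}.
By \eqref{par2}, we can fix $\eps$ so small that
\[\vartheta:=\mu\,\eps^{n-2s}=C_2\,\eps^{\,p(n+2-b)+q(n-b)-2-2s}<1.\]

\emph{Step 4.}
From now on the constants may depend on $\eps$.
Let
\[\Phi_J=\sum_{j=j_0}^J\mu^j\phi^+(\cdot/\eps^j).\]
Note that $\M[\phi^+(\cdot/\eps^j)]=\eps^{-2sj}(\M\phi^+)(\cdot/\eps^j)$.
We fix $j_0$ so large that $\Phi_J$ is supported in $B_{1/2}$ and $\eps^{-2sj_0}c_1e\geq V_0(1)\phi^+$.
Then, in $\widetilde L\Phi_J-V\Phi_J=\M\Phi_J+V_0(1)\Phi_J$, the term $V_0(1)\Phi_J$ is absorbed by the middle terms of \eqref{block}.
By \eqref{link}, the first term of \eqref{block} for the index $j<J$ is absorbed by the last term for the index $j+1$.
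What remains is the first term for the index $J$, which is at most $C(\mu\eps^{-2s})^J\chi_{\{r\leq C\eps^J\}}$, and the last term for the index $j_0$, which we call $-\Theta$.
\end{proof}

We can finally give the

\begin{proof}[Proof of Theorem \ref{singular}]
Let $L$ and $V$ be as above, and let $\Omega=B_1$.
Note that $V\geq0$ in $B_1$.

\emph{Step 1.}
We first construct a radial function $u$.
We claim that
\[\overline w=\sum_{k\geq0}(GV)^kG1\in L^2(B_1).\]
Indeed, if $V$ is replaced by $\min\{V,l\}$, each partial sum $y$ is a bounded function in $H^s_0(B_1)$ with $Ly\leq1+Vy$.
By \eqref{coercive}, $V_0(1)\int y^2\leq\int y$, and the claim follows by monotone convergence.

Define $w_0=0$ and
\[F_k(r)=1+\int_{(r,1)}\min\{V,k\}\,d(-w_k),\qquad w_{k+1}=GF_k.\]
By induction and Lemma \ref{reflection}, the functions $w_{k+1}-w_k$ and $F_{k+1}-F_k$ are bounded, nonnegative, radial and nonincreasing.
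Since $V$ is decreasing, $F_k\leq1+Vw_k$, and thus $w_k\leq\overline w$.
Hence $w_k$ increases to a radial nonincreasing function $u\leq\overline w$.
The differences $u-w_k$ are nonincreasing in $r$, so the convergence is uniform away from the origin, and $u$ is continuous for $0<r<1$.
The measures $d(-w_k)$ increase to $d(-u)$, and therefore
\[u=GF,\qquad F(r)=1+\int_{(r,1)}V\,d(-u).\]
Since $F\leq1+Vu$ and $V\in L^2(B_1)$, we have $F\in L^1(B_1)$, and $Lu=F$ in $B_1$ in the sense of distributions.

\emph{Step 2.}
We show that $u$ is strictly decreasing and unbounded.
Let $P$ be the measure $r^nd(-u)$ on $(0,1]$, which is finite and nonzero.
Let $\Phi\in C_c^\infty(B_1)$ be radial.
Since $\Delta_{\R^n}(x_i\Phi)=x_i\Delta_{\R^{n+2}}\Phi$, the same relation holds for the resolvents and the heat semigroups, and so $L(x_i\Phi)=x_i\widetilde L\Phi$.
Testing $Lu=F$ with ${\rm div}(x\Phi)$ we get
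\[\int_0^1u\,(r^n\widetilde L\Phi)'\,dr=\int_0^1F\,(r^n\Phi)'\,dr.\]
We integrate by parts.
There are no terms at $r=0$, because $u$ and $F$ are monotone and belong to $L^1(B_1)$.
As $dF=V\,du$, the result is
\begin{equation}\label{dual}
\int\bigl(\widetilde L\Phi-V\Phi\bigr)\,dP=0.
\end{equation}
If $u$ were constant on a subinterval of $(0,1)$, a nontrivial $\Phi\geq0$ supported in it would contradict \eqref{dual}, since $\widetilde L\Phi<0$ outside the support of $\Phi$.
Thus $u$ is strictly decreasing.

Suppose that $u$ is bounded.
We apply \eqref{dual} to radial mollifications, in $\R^{n+2}$, of the function $\Phi_J$ of Lemma \ref{barrier}.
The mollifications of $V\Phi_J$ are bounded by $C_Jr^{-2s}\in L^1(P)$ and converge pointwise for $r>0$.
Passing to the limit we obtain
\[0<\int\Theta\,dP\leq C\vartheta^J\eps^{-nJ}P\bigl((0,C\eps^J]\bigr)\leq C\vartheta^J\|u\|_{L^\infty}.\]
This is impossible for large $J$.
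Hence $u(r)\to\infty$ as $r\downarrow0$.

\emph{Step 3.}
Let $f=1$ in $[0,u(1^-)]$, and let $f(u(r))=F(r)$ for $0<r<1$.
Then $f'(u(r))=V(r)$.
Since $V$ is continuous and decreasing, $V(1)=0$, and $V(0^+)=\infty$, the function $f$ is $C^1$ and satisfies \eqref{f}.
Moreover $u=G[f(u)]$, so the iteration \eqref{iteration} stays below $u$ when $\lambda\leq1$.

We claim that $\lambda^*\leq1$.
Otherwise the minimal solution $u_1\leq u$ for $\lambda=1$ is bounded.
By convexity, $0\leq u-u_1\leq G[V(u-u_1)]$.
Iterating, $u-u_1\leq(GV)^k\overline w$, which tends to zero almost everywhere because it is the tail of a convergent series.
Then $u=u_1$, which contradicts Step 2.

It follows that $u^*\leq u$, and hence $\lambda^*f'(u^*)\leq V$.
Suppose that $u^*$ is bounded, so that it solves \eqref{pb} for $\lambda=\lambda^*$.
By \eqref{coercive} there is a bounded solution $\varphi\geq0$ in $H^s_0(B_1)$ of $L\varphi-\lambda^*f'(u^*)\varphi=1$.
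For small $t>0$ we have
\[L(u^*+t\varphi)\geq\lambda^*f(u^*+t\varphi)+t/2.\]
Thus $u^*+t\varphi$ is a bounded supersolution of \eqref{pb} for some $\lambda>\lambda^*$, which contradicts the definition of $\lambda^*$.
Therefore $u^*$ is unbounded.
Since $u^*\leq u$, its singularity is at the origin.
\end{proof}

\end{document}
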